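\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title{A Short Proof of the Conley Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53D40, 37J12}

\begin{abstract}
We give a short proof of Ginzburg's theorem that, on a closed
symplectically aspherical manifold, the minimal periods of a Hamiltonian
diffeomorphism with isolated fixed points are unbounded. The only input
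from Floer theory is Schwarz's action selector, through its spectrality,
continuity and triangle inequality. The argument makes no distinction
between degenerate and non-degenerate fixed points. It uses no index
iteration theory, local Floer homology, generating functions or
symplectically degenerate maxima.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

We show that the Conley conjecture for closed symplectically aspherical
manifolds follows from three standard properties of the action selector
and the fact that a finite set is displaceable. For these manifolds the
conjecture is a theorem of Ginzburg, \cite{Gi}. It had been proved earlier
by Salamon and Zehnder when the fixed points are weakly non-degenerate,
\cite{SZ}, by Franks and Handel for surfaces, \cite{FH}, and by Hingston
for tori, \cite{Hi}. (See \cite{GG:gaps,GG:rev,He} for other classes of
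manifolds.) The contribution of this paper is the proof; we claim no
novelty for the statement.

\subsection{Principal results}
We prove \cite[Theorem 1.1]{Gi} in the following form. The definitions are
recalled in Section \ref{sec:notation}.

\begin{Theorem}
\label{thm:main}
Let $W$ be a closed symplectically aspherical manifold and let $\varphi$
be a Hamiltonian diffeomorphism of $W$ whose fixed points are isolated.
Then, for every sufficiently large prime $p$, the map $\varphi$ has a
simple $p$-periodic point.
\end{Theorem}

A map with finitely many periodic points has isolated fixed points, so we
obtain

\begin{Corollary}
On a closed symplectically aspherical manifold, the set of periodic points
of every Hamiltonian diffeomorphism is infinite.
\end{Corollary}

\begin{Remark}
\label{rmk:contr}
The periodic points found in the proof are contractible. Moreover, the
only hypothesis on $\varphi$ that we use is that it has finitely many
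contractible fixed points.
\end{Remark}

\subsection{Methods}
\label{sec:methods}
In arbitrary dimension, all earlier proofs known to us split into two
cases, according to whether or not some periodic orbit is a
\emph{symplectically degenerate maximum}. This dichotomy originates in
\cite{Hi,Gi}. When there is no such orbit, one uses the index argument of
\cite{SZ} or, following Ginzburg and G\"urel, \cite{GG:rev}, and
\c{C}ineli, \cite{Ci}, the pair-of-pants product together with local Floer
homology. When there is one, a separate theorem is needed, and the larger
part of \cite{Gi} is devoted to it. That theorem has also been proved on
tori by means of generating functions, \cite{Ma}, and recently on all
closed symplectic manifolds by means of equivariant Floer theory,
\cite{BSWX}.

The closest earlier work is \cite{GG:rev}, from which we take the overall
strategy. Let $c$ be the action selector of the fundamental class and let
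$H^k$ be the $k$-th power of a Hamiltonian $H$ generating $\varphi$. If
iterations create no new periodic points, the numbers $c(H^k)/k$ range
over a finite set. It is therefore enough to show that each of them is
\emph{strictly} greater than their limit. In \cite[Theorem 1.2]{GG:rev}
this inequality is proved, using energy estimates for pair-of-pants
curves, under the assumption that all periodic orbits are isolated and
none is a symplectically degenerate maximum.

Our observation is that the strict inequality has a formal proof, for
which the nature of the fixed points is irrelevant. Let $G$ be a bump
function equal to one near the fixed points of $\varphi$ and supported in
a displaceable set. For small $\eps>0$, the composition $HG^{-\eps}$ has
the same fixed points as $H$, with all actions lowered by $\eps$. Hence
$c(HG^{-\eps})=c(H)-\eps$. On the other hand, displaceability gives an
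upper bound $c(G^s)\leq C$ independent of $s$. Finally, $H^m$ is the
product of $m$ conjugates of $HG^{-\eps}$ and a single factor $G^{m\eps}$.
Thus
$$
c(H^m)\leq m\,c(HG^{-\eps})+c(G^{m\eps})\leq m\big(c(H)-\eps\big)+C .
$$
In other words, we gain $\eps$ at each of the $m$ iterations and pay $C$
only once.

Each of the three steps has a precedent. Composing with the flow of a
small function that is constant near the fixed points, and then applying
the triangle inequality, is a Lusternik--Schnirelmann argument used by
Howard, \cite{Ho}, and by Buhovsky, Humili\`ere and Seyfaddini,
\cite{BHS}, to study the fixed point set of a single map. The bound on
$c(G^s)$ is the energy--capacity inequality, and our proof of it is the
usual one; see \cite{HZ,Os,Sc,Vi}. Rewriting a power of a product as a
product of conjugates is a standard device in the theory of partial
quasi-morphisms of Entov and Polterovich, \cite{EP}. To our knowledge,
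these steps have not previously been combined to prove the strict
inequality or the Conley conjecture.

We quote two results without proof: the existence of the action selector
(Theorem~\ref{thm:selector}) and the fact that the action spectrum has
measure zero. Both can be found in \cite{Sc}, which predates \cite{Hi,Gi}.
The triangle inequality for the selector rests on the pair-of-pants
product, which is used in \cite{Ci,GG:rev} but not in \cite{Gi}. Neither
quoted result concerns iterations or degenerate orbits in particular, and
both hold on $S^2$, where the Conley conjecture fails.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the conventions and the standard facts
about the action and the action selector. In Section \ref{sec:proof} we
state the above estimate as Proposition \ref{prop:gap} and deduce Theorem
\ref{thm:main} from it. The proposition is proved in
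Section~\ref{sec:gap}.

\section{Preliminaries}
\label{sec:prelim}

Nothing in this section is new.

\subsection{Notation and conventions}
\label{sec:notation}

\subsubsection{General}
In what follows, $(W,\omega)$ is a closed connected symplectic manifold of
positive dimension. We assume that it is \emph{symplectically aspherical}:
both $[\omega]$ and $c_1(TW)$ vanish on $\pi_2(W)$. For a contractible
loop $\gamma$, the integral of $\omega$ over a disk bounded by $\gamma$ is
then independent of the disk, and we denote it by $\Area(\gamma)$.

Let $\CH$ be the space of smooth functions $H\colon [0,1]\times W\to\R$
vanishing for $t$ near $0$ and $1$. These can also be regarded as
one-periodic in time. We write $H_t=H(t,\cdot)$ and use the sign
convention $i_{X_H}\omega=-dH$. The flow of $X_H$ is $\varphi_H^t$, where
$t\in[0,1]$, and $\varphi_H=\varphi_H^1$ is the \emph{Hamiltonian
diffeomorphism} generated by $H$.

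Fix a smooth function $\beta\geq 0$ on $[0,1]$ which vanishes near the
end-points and has integral one, and set $B(t)=\int_0^t\beta$. An
arbitrary Hamiltonian $H_t$ can be replaced by $\beta(t)H_{B(t)}\in\CH$,
and this only reparametrizes its flow. Thus nothing is lost by working
in~$\CH$.

The space $\CH$ is a group with unit $0$ and with the operations
\begin{equation}
\label{eq:product}
(KH)_t=K_t+H_t\circ(\varphi_K^t)^{-1},\qquad
(H^{-1})_t=-H_t\circ\varphi_H^t ,
\end{equation}
and $\varphi_{KH}^t=\varphi_K^t\circ\varphi_H^t$. \emph{Products and powers
of elements of $\CH$ always refer to this group structure.} In particular,
$H^k$ generates $(\varphi_H)^k$.

\subsubsection{Periodic points and actions}
For $x\in W$, let $\gamma_H^x$ be the path $t\mapsto\varphi_H^t(x)$,
$t\in[0,1]$. A fixed point $x$ of $\varphi_H$ is \emph{contractible} if
the loop $\gamma_H^x$ is contractible. The set of such points is denoted
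by $\CP(H)$. A \emph{$k$-periodic point} is a fixed point of
$(\varphi_H)^k$. It is \emph{simple} if its minimal period is $k$, and
\emph{contractible} if it lies in $\CP(H^k)$. (By Lemma
\ref{lemma:action}(i) below, the last condition means that the
$k$-periodic orbit of $H$ through the point is contractible.)

The \emph{action} of $x\in\CP(H)$ and the \emph{action spectrum} of $H$
are
$$
A_H(x)=-\Area(\gamma_H^x)+\int_0^1H_t\big(\gamma_H^x(t)\big)\,dt
\quad\text{and}\quad
\CS(H)=A_H\big(\CP(H)\big).
$$
For every $H$, the set $\CS(H)\subset\R$ has measure zero; see
\cite{HZ,Sc}. Consequently,
\begin{equation}
\label{eq:const}
\text{\emph{a continuous map from an interval to $\CS(H)$ is constant.}}
\end{equation}

\begin{Lemma}
\label{lemma:action}
Let $K,H\in\CH$.
\begin{enumerate}
\item[(i)] For every $x\in W$, the path $\gamma_{KH}^x$ is homotopic with
fixed end-points to the path $\gamma_H^x$ followed by $\gamma_K^y$, where
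$y=\varphi_H(x)$.
\item[(ii)] If $x\in\CP(H)$ and $k\geq1$, then $x\in\CP(H^k)$ and
$A_{H^k}(x)=kA_H(x)$.
\item[(iii)] $\CS(KHK^{-1})=\CS(H)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Denote by $\Gamma$ the concatenated path in (i), and consider the map
$u(s,t)=\varphi_K^s(\varphi_H^t(x))$ on the triangle
$0\leq s\leq t\leq1$. Its restriction to the diagonal is $\gamma_{KH}^x$,
and its restriction to the other two sides is $\Gamma$. This proves (i).

Now let $x\in\CP(KH)$. Since
$\omega(\partial_su,\partial_tu)=-\partial_t\big(K_s(u)\big)$, we have
$$
\Area(\gamma_{KH}^x)-\Area(\Gamma)=\int u^*\omega
=\int_0^1\Big(K_s\big(u(s,s)\big)-K_s\big(u(s,1)\big)\Big)\,ds .
$$
Together with \eqref{eq:product}, this gives
\begin{equation}
\label{eq:broken}
A_{KH}(x)=-\Area(\Gamma)+\int_0^1H_t\big(\gamma_H^x(t)\big)\,dt
+\int_0^1K_t\big(\gamma_K^y(t)\big)\,dt .
\end{equation}
Assertion (ii) follows by induction from (i) and \eqref{eq:broken} with
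$K=H^{k-1}$. Next, interchanging $(H,x)$ and $(K,y)$ changes only the
starting point of the loop $\Gamma$. Hence $y\in\CP(HK)$ by (i), and
$A_{HK}(y)=A_{KH}(x)$ by \eqref{eq:broken}. By symmetry,
$\CS(KH)=\CS(HK)$. Replacing $H$ by $HK^{-1}$, we obtain (iii).
\end{proof}

\subsection{The action selector}
All the Floer theory we need is contained in

\begin{Theorem}[Schwarz, \cite{Sc}]
\label{thm:selector}
There is a function $c\colon\CH\to\R$ with the following properties:
\begin{enumerate}
\item[(AS1)] Spectrality: $c(H)\in\CS(H)$ for all $H$.
\item[(AS2)] Continuity: $c$ is continuous with respect to the $C^0$-norm.
\item[(AS3)] Triangle inequality: $c(KH)\leq c(K)+c(H)$ for all $K$ and
$H$.
\end{enumerate}
\end{Theorem}

Namely, $c(H)$ is the lowest action level at which the fundamental class
of $W$ appears in the filtered Floer homology of $H$. For an account in
the sign conventions used here, and with no normalization imposed on $H$,
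see \cite[Section 2.4]{GG:rev}.

The selector is invariant under conjugation:
\begin{equation}
\label{eq:conj}
c(KHK^{-1})=c(H).
\end{equation}
Indeed, the function $s\mapsto c\big((sK)H(sK)^{-1}\big)$ on $[0,1]$ is
continuous by (AS2) and takes values in $\CS(H)$ by (AS1) and Lemma
\ref{lemma:action}(iii). By \eqref{eq:const}, it is constant.

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

The theorem is a consequence of the following estimate, proved in Section
\ref{sec:gap}.

\begin{Proposition}
\label{prop:gap}
Let $H\in\CH$ be such that $\CP(H)$ is finite. Then there are constants
$\eps>0$ and $C$ such that
$$
c(H^m)\leq m\big(c(H)-\eps\big)+C\quad\text{for all integers } m\geq1 .
$$
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\varphi=\varphi_H$ with $H\in\CH$. The fixed point set of $\varphi$
is compact and discrete, and hence $\CP(H)$ and $\CS(H)$ are finite. As
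stated in Remark~\ref{rmk:contr}, this is our only use of the hypothesis.

The free homotopy class of $\gamma_H^x$ is a locally constant function of
$x$ on the compact set of all fixed points, so only finitely many classes
occur. Let $N$ be an upper bound for the orders in $\pi_1(W)$ of those
that have finite order. Call a prime $p>N$ \emph{bad} if $\varphi$ has no
simple contractible $p$-periodic point. We need to show that there are
only finitely many bad primes.

Let $p$ be bad and let $x\in\CP(H^p)$. Then $x$ is a fixed point of
$\varphi$, because $p$ is prime. By Lemma \ref{lemma:action}(i), the
$p$-th power of the loop $\gamma_H^x$ is contractible. Thus the order of
this loop is $1$ or $p$, and it must be $1$ since $p>N$. Therefore
$x\in\CP(H)$. By Lemma \ref{lemma:action}(ii) and (AS1), we conclude that
\begin{equation}
\label{eq:bad}
\CP(H^p)=\CP(H)\quad\text{and}\quad c(H^p)/p\in\CS(H)
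\quad\text{for every bad prime } p.
\end{equation}

Suppose that bad primes exist. Since $\CS(H)$ is finite, the ratio
$c(H^p)/p$ attains its minimum $a$ over all bad primes at some bad prime
$q$. By \eqref{eq:bad}, Proposition \ref{prop:gap} applies to $H^q$. Let
$\eps>0$ and $C$ be the resulting constants. Given a bad prime $p>q$,
write $p=mq+r$ with $m\geq1$ and $0<r<q$. By the choice of $a$, (AS3) and
the proposition,
$$
(mq+r)\,a\leq c(H^p)\leq c\big((H^q)^m\big)+r\,c(H)
\leq m(qa-\eps)+C+r\,c(H).
$$
Hence $m\eps\leq C+q\,|c(H)-a|$. The right-hand side does not depend on
$p$. Thus $m$ is bounded, and so is $p$.
\end{proof}

\section{Proof of Proposition \ref{prop:gap}}
\label{sec:gap}

\subsection{Shifting the action}
Let $F$ be a smooth function on $W$. For $s\in\R$, define $G^s\in\CH$ by
\begin{equation}
\label{eq:G}
G^s(t,x)=s\,\beta(t)\,F(x).
\end{equation}
The flow of $G^s$ at time $t$ is the flow of $F$ at time $sB(t)$. In
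particular, it preserves $F$. Hence $G^sG^{s'}=G^{s+s'}$ by
\eqref{eq:product}, i.e., $G^s$ is a one-parameter subgroup of $\CH$. We
will apply the next lemma twice.

\begin{Lemma}
\label{lemma:shift}
Assume that $F$ is equal to a constant $b$ on an open set $V$. Let
$K\in\CH$ and let $I$ be an interval containing $0$ such that
$\CP(KG^s)\subset V$ for all $s\in I$. Then
$$
c(KG^s)=c(K)+sb\quad\text{for all } s\in I.
$$
\end{Lemma}

\begin{proof}
The flow of $F$ fixes every point $x\in V$. For such a point we therefore
have $\gamma_{KG^s}^x=\gamma_K^x$ and, by \eqref{eq:product},
$(KG^s)_t=K_t+s\beta(t)b$ along this path. For $s\in I$, both $\CP(KG^s)$
and $\CP(K)=\CP(KG^0)$ are contained in $V$. It follows that these two
sets coincide and that $A_{KG^s}=A_K+sb$ on them. By (AS1) and (AS2), the
function $s\mapsto c(KG^s)-sb$ is a continuous map from $I$ to $\CS(K)$.
By \eqref{eq:const}, it is constant.
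\end{proof}

\subsection{The bump function}
\label{sec:bump}
Let $H$ be as in the proposition. Since $\CP(H)$ is finite, there is a
smooth function on $W$ with no critical points in $\CP(H)$. For a small
positive time, its Hamiltonian flow maps the finite set $\CP(H)$ into the
complement of $\CP(H)$. Hence there exist $D\in\CH$ and an open set
$U\supset\CP(H)$ such that
$$
\varphi_D(U)\cap U=\emptyset .
$$
Choose a smooth function $F$ with $\supp F\subset U$ and with $F\equiv1$
on an open set $V_1\supset\CP(H)$. Define $G^s$ by \eqref{eq:G}.

\subsection{Two estimates}
First, we claim that
\begin{equation}
\label{eq:gain}
c(HG^{-\eps})=c(H)-\eps\quad\text{for some }\eps>0 .
\end{equation}
By Lemma \ref{lemma:shift} with $K=H$, $V=V_1$ and $b=1$, it suffices to
check that $\CP(HG^s)\subset V_1$ for all $s$ near $0$. If this fails,
there are $s_i\to0$ and points $x_i\in\CP(HG^{s_i})$ outside $V_1$. After
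passing to a subsequence, $x_i\to x\notin V_1$. The contractible loops
$\gamma_{HG^{s_i}}^{x_i}$ converge uniformly to $\gamma_H^x$, which is
therefore a contractible loop. Thus $x\in\CP(H)\subset V_1$, a
contradiction.

Second, we claim that
\begin{equation}
\label{eq:cost}
c(G^s)\leq C:=c(D^{-1})+c(D)\quad\text{for all } s\in\R .
\end{equation}
Indeed, $\varphi_{G^s}$ preserves $\supp F$, while $\varphi_D$ displaces
it. Hence $\varphi_D\circ\varphi_{G^s}$ has no fixed points in $\supp F$.
Lemma \ref{lemma:shift} with $K=D$, $V=W\smallsetminus\supp F$, $b=0$ and
$I=\R$ gives $c(DG^s)=c(D)$. By (AS3),
$c(G^s)\leq c(D^{-1})+c(DG^s)=C$.

\subsection{Iteration}
Set $L=HG^{-\eps}$, so that $H=LG^\eps$. In the group $\CH$ we have the
telescoping identity
$$
H^m=L\,\big(G^{\eps}LG^{-\eps}\big)\big(G^{2\eps}LG^{-2\eps}\big)\cdots
\big(G^{(m-1)\eps}LG^{-(m-1)\eps}\big)\,G^{m\eps}.
$$
The first $m$ factors are conjugates of $L$. Using (AS3) and
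\eqref{eq:conj}, and then \eqref{eq:gain} and \eqref{eq:cost}, we obtain
$$
c(H^m)\leq m\,c(L)+c(G^{m\eps})\leq m\big(c(H)-\eps\big)+C .
$$
Proposition \ref{prop:gap} is proved, and with it Theorem \ref{thm:main}.
\qed

\begin{Remark}
In this section the finiteness of $\CP(H)$ served only to displace this
compact set. Hence Proposition \ref{prop:gap} holds whenever $\CP(H)$ is
displaceable, and the conclusion of Theorem \ref{thm:main} holds whenever,
in addition, $\CS(H)$ is finite. Furthermore, the condition
$c_1(TW)|_{\pi_2(W)}=0$ was needed only to quote Theorem
\ref{thm:selector} from \cite{Sc}. With the selector of \cite{Oh} in its
place, the same proof applies to every closed symplectic manifold with
$[\omega]|_{\pi_2(W)}=0$; cf.\ \cite{Ci,GG:rev}.
\end{Remark}

\end{document}
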